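\documentclass[reqno]{amsart}

\usepackage{amsmath}
\usepackage{amsthm}
\usepackage{amssymb}
\usepackage{enumerate}
\usepackage{palatino}
\usepackage[margin=1.35in]{geometry}

\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\U}{\mathrm{U}}
\newcommand{\SL}{\mathrm{SL}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\im}{Im}
\newcommand{\br}[1]{\langle #1\rangle}

\subjclass[2020]{05B15, 05B35, 15A15.}

\keywords{Alon--Tarsi conjecture, Rota's basis conjecture, powers of the determinant, integration over unitary groups}

\title{Rota's basis conjecture with two copies of each basis}
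\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The Alon--Tarsi conjecture says that the numbers of even and odd Latin squares of even order $n$ differ. It implies Rota's basis conjecture in dimension $n$ and characteristic zero. We prove a $k$-fold form of the Alon--Tarsi conjecture for every $k\geq 2$ and every sufficiently large $n$, even or odd. Consequently, in characteristic zero, $k$ copies of any $n$ bases of an $n$-dimensional space can be partitioned into $kn$ transversal bases. For general $n$ this was previously known only when $k\geq n/2$. We also obtain Rota's conjecture itself, in all large even dimensions, when the bases come in equal pairs. The proof reduces coefficients of $\det(X)^n$, modulo a prime close to $n$, to integrals over products of copies of $\SU(2)$ or $\SU(3)$. The case $k=1$ remains open.
\end{abstract}

\maketitle

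\section{Introduction}

Let $k$, $\ell$, $q$ be positive integers and put $n:=\ell q$. Divide the rows of a $kq\times kq$ matrix $\alpha$ of nonnegative integers into $q$ \emph{blocks} of $k$ consecutive rows. We call $\alpha$ a \emph{$(k,\ell)$-pattern of order $n$} if each row sums to $n$ and, in each column, the $k$ entries lying in any one block sum to $\ell$. The columns then also sum to $n$. For any $m\times m$ matrix $\beta$ of nonnegative integers with total $rm$, write $c_\beta$ for the coefficient of $X^\beta:=\prod X_{uc}^{\beta_{uc}}$ in $\det(X)^r$, and put
$$\br{\beta}:=c_\beta\prod_{u,c}\beta_{uc}!.$$
The only $(1,1)$-pattern of order $n$ is the all-ones matrix $J_n$. Up to sign, $c_{J_n}$ is the number of even Latin squares of order $n$ minus the number of odd ones. It vanishes for odd $n\geq 3$.

\begin{conj}[Alon--Tarsi \cite{alontarsi}]\label{AT}
If $n$ is even, then $c_{J_n}\neq 0$.
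\end{conj}

Drisko \cite{drisko} and Glynn \cite{glynn} proved this for $n=p+1$ and $n=p-1$ respectively, where $p$ is an odd prime, and Juenemann \cite{juenemann} has added some individual orders. Alpoge \cite{alpoge} bounded $c_{J_n}$ from above by writing it as an integral over $\SU(n)$. Much of the interest of the conjecture comes from Rota's basis conjecture. This asserts that any $n$ bases of an $n$-dimensional vector space can be partitioned into $n$ \emph{transversal bases}, that is, bases containing one vector from each of the given ones. In characteristic zero it follows from $c_{J_n}\neq 0$ \cite{huangrota, onn}.

Montgomery and Sauermann \cite{montgomerysauermann} showed that there are always $(1-o(1))n$ disjoint transversal bases. If one insists on an exact partition, the natural relaxation is to take $k$ copies of each basis and ask for $kn$ transversal bases. Yeliussizov \cite{yeliussizov} proved that over $\C$ some $k$ suffices. Ercan \cite{ercanlinear} recently showed that in characteristic zero every $k\geq n/2$ suffices. He also showed that $k=2$ suffices for almost all even $n$, for $p-2\leq n\leq p+4$, and for $n=2p$ and $n=2p-2$, and that Conjecture \ref{AT} would give $k=2$ for all $n$. We prove the analogue of Conjecture \ref{AT} for every $k\geq 2$, with no condition on parity and no exceptional large orders.

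\begin{thm}\label{main}
Fix $\ell\geq 1$ and let $n$ be a sufficiently large multiple of $\ell$. Then for every $k\geq 2$ there is a $(k,\ell)$-pattern $\alpha$ of order $n$ with $c_\alpha\neq 0$.
\end{thm}

We do not prove any new case of Conjecture \ref{AT} itself, and we have not computed the threshold for $n$, which depends only on $\ell$. The cases $\ell=1$ and $\ell=2$ give the following.\footnote{Together with Ercan's bound for the finitely many remaining $n$, part (a) shows that a single $k$ works in every dimension.}

\begin{cor}\label{rota}
Let $n$ be sufficiently large, and let $B_1,\ldots,B_n$ be bases of an $n$-dimensional vector space over a field of characteristic zero.
\begin{enumerate}[\upshape (a)]
\item For every $k\geq 2$ there are $kn$ transversal bases which together use each vector of each $B_i$ exactly $k$ times.
\item If $n$ is even and $B_{2i-1}=B_{2i}$ for all $i$, then Rota's basis conjecture holds for $B_1,\ldots,B_n$.
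\end{enumerate}
\end{cor}

We will keep track of signs with anticommuting variables. For a polynomial $F$ in such variables, $\int F$ denotes the coefficient in $F$ of the product of all of them, taken in a fixed order. Replacing a vector $\theta$ of variables by $M\theta$ in $F$ multiplies $\int F$ by $\det M$. Let $\theta_1,\ldots,\theta_m,\eta_1,\ldots,\eta_m$ be vectors of $r$ anticommuting variables each. The products $\theta_u\cdot\eta_c$ commute, and for a suitable order $\int\exp(\sum X_{uc}\,\theta_u\cdot\eta_c)=\det(X)^r$. Hence
\begin{equation}\label{grassmann}
\br{\beta}=\int\prod_{u,c}(\theta_u\cdot\eta_c)^{\beta_{uc}}.
\end{equation}

\begin{proof}[Proof of Corollary \ref{rota}]
This is the argument of Onn \cite{onn}; compare \cite[Proposition 2.1]{ercanlinear}. Let $\alpha$ be as in Theorem \ref{main}. Attach to each row $u$ of $\alpha$ an invertible $n\times n$ matrix $M_u$, whose columns we regard as a basis. By \eqref{grassmann},
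\begin{equation}\label{onn}
\int\prod_{u,c}(M_u\theta_u\cdot\eta_c)^{\alpha_{uc}}=\br{\alpha}\prod_u\det M_u\neq 0.
\end{equation}
Expand the left-hand side in the variables $\theta_{u,j}$. A surviving term distributes the $n$ vectors of each $M_u$ among the columns of $\alpha$, with $\alpha_{uc}$ of them going to column $c$. Its value is, up to sign, the product over $c$ of the determinant of the $n$ vectors sent to $c$. Some term is nonzero, and in it every column receives a basis containing $\ell$ vectors from each block.

For (a), take $\ell=1$ and attach $B_i$ to all rows of the $i$th block. For (b), take $k=\ell=2$ and attach $B_{2i}$ to both rows of the $i$th block. Each of the $n$ columns receives two vectors of $B_{2i}$, and each vector of $B_{2i}$ is used twice. The resulting $2$-regular bipartite graph splits into two perfect matchings, which we assign to $B_{2i-1}$ and $B_{2i}$.
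\end{proof}

In (a) the $k$ copies of $B_i$ need not be equal. The bases may also be revealed one at a time and placed irrevocably, by the method of Bollen and Draisma \cite{bollendraisma}. Indeed, the sum over the placements of the unrevealed bases depends on them only through the product of their determinants, so each new basis can be placed in a way that keeps this sum nonzero. Bollen and Draisma showed that for $k=1$ this online version is false over $\C$ in every odd dimension $n\geq 3$. Thus two is the least possible online multiplicity in all large odd dimensions.

Theorem \ref{main} also determines, with one exception, the degrees of the invariants that detect the determinant tensor $\varepsilon\in(\C^n)^{\otimes n}$. For odd $n$ there is no exception.

\begin{cor}\label{invariants}
Let $n$ be sufficiently large. Some homogeneous $\SL_n(\C)^n$-invariant polynomial of degree $D>0$ on $(\C^n)^{\otimes n}$ is nonzero at $\varepsilon$ if and only if either $D=kn$ with $k\geq 2$, or $D=n$ and $c_{J_n}\neq 0$.
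\end{cor}

\begin{proof}
Regard a $(k,1)$-pattern $\alpha$ as a bipartite graph. Put a tensor $T$ at each column, with its $i$th factor on the edge leading to the $i$th block, and contract with a determinant at each row. This defines an invariant of degree $kn$ in $T$. By the expansion of \eqref{onn} with all $M_u=1$, its value at $\varepsilon$ is $\pm c_\alpha$. The centre of $\SL_n(\C)$ forces $n\mid D$. Finally, the determinant is the only invariant multilinear form in $n$ vectors up to scale, so every invariant of degree $n$ is a multiple of the one attached to $J_n$.
\end{proof}

Theorem \ref{main} rests on two propositions. The first replaces the coefficients $c_\alpha$ by integrals over $\SU(k)^q$. Let $p>k$ be a prime such that $h:=n+k-p$ satisfies $0\leq h\leq q$. Put $I:=\{0,\ldots,q-1\}$, and call the elements of $I\times I$ \emph{cells}. For $a,C\in I$, let $S_C\in\SU(k)$, let $\Phi_a$ be a $k\times h$ matrix, and let $\chi_C$ be an $h\times k$ matrix. We take $\Phi_0=0$, and we take the entries of the other $\Phi_a$ and of all the $\chi_C$ to be distinct anticommuting variables. The matrices
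$$Y_{aC}:=(1+\Phi_a\chi_C)S_C$$
are invertible and have commuting entries. For $C\neq D$ and $1\leq v,w\leq k$, put
$$t_a(C,v;D,w):=(Y_{aC}^{-1}Y_{aD})_{vw}\,(Y_{aD}^{-1}Y_{aC})_{wv},$$
and say that this factor \emph{occupies} the cells $(a,C)$ and $(a,D)$. Fix distinct $C_1,\ldots,C_h\in I$ and call the cells $(0,C_i)$ \emph{reserved}. Let $\ell_{aC}:=\ell-1$ if $(a,C)$ is reserved and $\ell_{aC}:=\ell$ otherwise, and put
$$B:=\prod_{a,C}\det(Y_{aC})^{\ell_{aC}},\qquad Q:=\prod_{i=1}^h\prod_{v=1}^k(\chi_{C_i})_{iv}.$$
Let $\Z_{(p)}$ be the ring of rationals with denominator prime to $p$. Call $f$ \emph{admissible} if it is a $\Z_{(p)}$-linear combination of products of factors $t_a(C,v;D,w)$, in each of which every cell $(a,C)$ is occupied at most $\ell_{aC}$ times. All Haar measures have total mass one.

\begin{prop}\label{criterion}
Suppose that for some admissible $f$ the number
$$\mathcal{I}(f):=\int_{\SU(k)^q}\Big(\int QBf\Big)\,dS$$
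is a unit of $\Z_{(p)}$. Then some $(k,\ell)$-pattern $\alpha$ of order $n$ has $c_\alpha\neq 0$.
\end{prop}

For example, if $n+k$ is prime, then we may take $h=0$ and $\mathcal{I}(1)=1$. For $k=\ell=1$ this is Glynn's theorem. In general we will take $f$ to be a product of many differences $t_a-t_b$. Each difference vanishes at $\Phi=0$, so a long enough product uses up all the variables $\Phi$, and only first-order terms survive. These involve commutators of $k\times k$ matrices, which is where we need $k\geq 2$.

The second proposition says where to put the differences. Put $s:=70$, and split $I$ into consecutive intervals $I_0=\{0\},I_1,\ldots,I_L$, with $|I_j|=s$ for $0<j<L$ and $s\leq|I_L|<2s$.

\begin{prop}\label{graph}
Fix $\ell$ and let $n=\ell q$ be sufficiently large. Let $p$ be a prime with $n/2\leq p\leq n-\ell$, and let $1\leq d\leq 3n^{3/5}$. There is a matrix $R$, indexed by $(I\setminus\{0\})^2$, with the following properties.
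\begin{enumerate}[\upshape (i)]
\item Its entries lie in $\{0,\ldots,\ell\}$, its row and column sums equal $d$, and $p\nmid\br{R}$.
\item To each $(a,C)\in I_i\times I_j$ with $R_{aC}>0$ one can attach \emph{partners} $b\in I_{i-1}$ and $D\in I_{j-1}$ so that the \emph{squares} $\{a,b\}\times\{C,D\}$ are pairwise disjoint.
\end{enumerate}
\end{prop}

The idea of working modulo a prime near $n$, and of taking differences between patterns to isolate a coefficient of a smaller power of the determinant, is due to Ercan \cite{ercanlinear}. He splits off $\det(X)^{p-1}$ by Glynn's congruence. We split off $\det(X)^{p-k}$ instead, which is what brings in $\SU(k)$ and its commutators. We now prove the two propositions and then the theorem.

\section{Proof of Proposition \ref{criterion}}

We begin with an extension of Glynn's congruence \cite{glynn}, which is the case $k=1$.

\begin{lem}\label{gaussian}
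Let $1\leq k<p$ with $p$ prime, and put $r:=p-k$. Let $\beta$ be an $m\times m$ matrix of nonnegative integers with total $rm$. If $x_1,\ldots,x_m$ are independent standard complex Gaussian vectors in $\C^k$, then $\E\prod_{u,c}(x_u\cdot\bar{x}_c)^{\beta_{uc}}$ is an integer congruent to $(-1)^{rm}\br{\beta}$ modulo $p$.
\end{lem}

\begin{proof}
For small $X$ we have $\E\exp(-\sum X_{uc}\,x_u\cdot\bar{x}_c)=\det(1+X)^{-k}$. So the expectation in question is $(-1)^{rm}\prod\beta_{uc}!$ times the coefficient of $X^\beta$ in $\det(1+X)^{-k}$, a power series with integer coefficients. By homogeneity, $c_\beta$ is the coefficient of $X^\beta$ in
$$\det(1+X)^r=\det(1+X)^p\det(1+X)^{-k}.$$
Now $\det(1+X)^p\equiv 1$ modulo $p$ and the monomials $X_{uc}^p$. Hence the two coefficients agree modulo $p$ if all $\beta_{uc}<p$. Otherwise $p$ divides $\prod\beta_{uc}!$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{criterion}]
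Put $r:=p-k=n-h$ and $m:=kq$. Index both rows and columns by $I\times\{1,\ldots,k\}$, so that block $a$ consists of the rows $(a,1),\ldots,(a,k)$.

\emph{Step 1: removing block $0$.} Let $\alpha'$ be the part of a pattern lying outside block $0$. With vectors $\theta_u,\eta_c$ of length $n$, integrate $\prod(\theta_u\cdot\eta_c)^{\alpha'_{uc}}$ over the $\theta_u$ with $u$ outside block $0$. The result $\Omega(\alpha')$ is homogeneous of degree $n-\ell$ in each $\eta_c$. We claim that if $\Omega(\alpha')\neq 0$, then $\alpha'$ extends to a pattern $\alpha$ with $c_\alpha\neq 0$.

To see this, consider
$$w(y):=\int\Omega(\alpha')\prod_c\prod_{i=1}^{\ell}(y_{c,i}\cdot\eta_c).$$
This is a nonzero $\SL_n(\R)$-invariant multilinear form in the $\ell m=kn$ vectors $y_{c,i}\in\R^n$. By the first fundamental theorem of invariant theory \cite{weyl}, it is a real linear combination of products of $k$ determinants, indexed by the partitions of these vectors into $k$ sets of size $n$. As $w\neq 0$, its Euclidean inner product with one of these products is nonzero. Use the corresponding $k$ sets as the rows of block $0$, the entry in column $c$ being the number of vectors $y_{c,i}$ in the set. This gives a pattern $\alpha$, and by \eqref{grassmann} the inner product is $\pm\br{\alpha}$. The claim follows.

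\emph{Step 2: reduction modulo $p$.} By a \emph{truncated pattern} we mean an $m\times m$ matrix $\alpha$ of nonnegative integers such that the rows in block $0$ sum to $r$, the other rows sum to $n$, and the entries of column $(C,v)$ in block $a$ sum to $\ell_{aC}$. From now on let $\theta_u,\eta_c$ have length $r$, and let $\psi_u,\xi_c$ be further vectors of anticommuting variables of length $h$, except that $\psi_u:=0$ for $u$ in block $0$. Put $Q':=\prod_{i=1}^h\prod_{v=1}^k\xi_{(C_i,v),i}$, and for a truncated pattern $\alpha$ define the integer
$$Z(\alpha):=\int Q'\prod_{u,c}(\theta_u\cdot\eta_c+\psi_u\cdot\xi_c)^{\alpha_{uc}}.$$
Integrating first over the rows outside block $0$ produces $\Omega(\alpha')$, in the variables $(\eta_c,\xi_c)$. By Step 1 it therefore suffices to find a truncated pattern with $Z(\alpha)\neq 0$.

Expand the product. There are $kh(q-1)$ variables $\psi_{u,i}$, so a surviving term has that many factors $\psi_u\cdot\xi_c$. It therefore has exactly $rm$ factors $\theta_u\cdot\eta_c$. Applying \eqref{grassmann} and Lemma \ref{gaussian} to each term gives
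\begin{equation}\label{congruence}
Z(\alpha)\equiv\pm\,\E\int Q'\prod_{u,c}(x_u\cdot\bar{x}_c+\psi_u\cdot\xi_c)^{\alpha_{uc}}\pmod{p},
\end{equation}
where the right-hand side is an integer and the sign does not depend on $\alpha$.

\emph{Step 3: passing to $\SU(k)$.} Let $A_a$ and $\Psi_a$ be the matrices with rows $x_{(a,v)}$ and $\psi_{(a,v)}$. Let $S_C$ and $\Xi_C$ be the matrices with columns $\bar{x}_{(C,v)}$ and $\xi_{(C,v)}$, so that for the moment $S_C=A_C^*$. The factors in \eqref{congruence} are the entries of the $k\times k$ matrices
$$W_{aC}:=A_aS_C+\Psi_a\Xi_C.$$
A \emph{bracket in block $a$} is the determinant of $k$ columns chosen from the matrices $W_{aC}$, $C\in I$. Let $\Pi$ be a product of brackets that uses each column of each $W_{aC}$ exactly $\ell_{aC}$ times. It has $r$ brackets in block $0$ and $n$ brackets in every other block. Each bracket is linear in each row of its block. So $\Pi$ is an integer linear combination of the products that appear in \eqref{congruence}, for various truncated patterns.

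To compute $\int Q'\Pi$, treat the $A_a$ and the $S_C$ as independent and substitute $\Psi_a=A_a\Phi_a$. Then $W_{aC}=A_a(S_C+\Phi_a\Xi_C)$, so each bracket in block $a$ contributes a factor $\det A_a$. For $a\neq 0$ the substitution contributes $\det(A_a)^{-h}$. Hence
$$\int Q'\Pi=\prod_{a\in I}\det(A_a)^r\cdot G(S_0,\ldots,S_{q-1}),$$
where $G$ is the same integral with $S_C+\Phi_a\Xi_C$ in place of $W_{aC}$. It is a polynomial, homogeneous of degree $kr$ in each $S_C$.

We now use Alpoge's identity \cite[Corollary 5]{alpoge}: for a $k\times k$ matrix $\gamma$ of nonnegative integers with total $kr$,
$$\br{\gamma}=H\int_{\SU(k)}S^\gamma\,dS,\qquad H:=\prod_{j=0}^{k-1}\frac{(r+j)!}{j!}.$$
For a standard complex Gaussian matrix $A$ we have $\E\det(A)^r\bar{A}^\gamma=\br{\gamma}$. Since Haar measure is invariant under transposition, it follows that
\begin{equation}\label{haar}
\E\int Q'\Pi=H^q\int_{\SU(k)^q}G(S)\,dS.
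\end{equation}
Here $p\nmid H$, because $r+k-1=p-1$.

For $S_C\in\SU(k)$, substitute $\Xi_C=\chi_CS_C$. This substitution has determinant one. It turns $Q'$ into $Q$, and $S_C+\Phi_a\Xi_C$ into $Y_{aC}$. Now $B$ is a product of brackets in the columns of the $Y_{aC}$, of the kind just considered. By Cramer's rule, exchanging column $v$ of $Y_{aC}$ with column $w$ of $Y_{aD}$ multiplies $\det Y_{aC}\det Y_{aD}$ by $t_a(C,v;D,w)$. So for admissible $f$, the product $Bf$ is a $\Z_{(p)}$-linear combination of such products of brackets. By \eqref{congruence} and \eqref{haar}, $H^q\mathcal{I}(f)$ is congruent modulo $p$ to a $\Z_{(p)}$-linear combination of the integers $Z(\alpha)$. If $\mathcal{I}(f)$ is a unit, one of these integers is nonzero.
\end{proof}

\section{Proof of Proposition \ref{graph}}

We identify a matrix of nonnegative integers with a bipartite multigraph, whose parallel edges are distinguished from one another. If $\Gamma$ is $r$-regular, then $\br{\Gamma}$ is the sum, over the ordered decompositions of $\Gamma$ into $r$ perfect matchings, of the product of the signs of the matchings. Relabelling the vertices changes it at most by a sign. The next lemma is taken from \cite[Theorem 6]{ercanprime}.

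\begin{lem}\label{prune}
Let $\Gamma$ be a regular bipartite multigraph with $p\nmid\br{\Gamma}$, and let $T$ be a set of edges at one vertex $x$. Then $\Gamma$ has a $|T|$-regular spanning subgraph $\Gamma'$ containing $T$ with $p\nmid\br{\Gamma'}$.
\end{lem}

\begin{proof}
Let $r$ be the degree. Reordering the matchings preserves the weight of a decomposition. So $\br{\Gamma}$ is $\binom{r}{|T|}$ times the sum over those decompositions whose first $|T|$ matchings pass through $T$. Grouping these by the union $\Gamma'$ of the first $|T|$ matchings gives
$$\br{\Gamma}=\binom{r}{|T|}\sum_{\Gamma'}\br{\Gamma'}\br{\Gamma\setminus\Gamma'},$$
and some term is prime to $p$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{graph}]
Implied constants depend only on $\ell$. Since $p-1\leq\ell(q-1)$, there is a $(p-1)$-regular bipartite multigraph $\Gamma$ with $q-1$ vertices on each side and all multiplicities at most $\ell$. Lemma \ref{gaussian} with $k=1$ gives $\br{\Gamma}\equiv\pm((p-1)!)^{q-1}\not\equiv 0\pmod{p}$. Use Lemma \ref{prune} to lower the degree to $(2s+1)d$.

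Next we select $s$ rows and then $s$ columns, lowering the degree by $d$ at each selection. Suppose that we are selecting a row, and let $V$ be the set of neighbours of the rows already selected. Then $O(d^2)$ edges meet $V$, so all but $O(d)$ rows have at most $d$ edges into $V$. Select a new row with this property. Apply Lemma \ref{prune} at this row, discarding $d$ of its edges, including all those into $V$. Select the columns in the same way, avoiding also the $O(d)$ columns adjacent to selected rows. All this is possible because $d=o(q)$.

The result is a $d$-regular multigraph $R$ with $p\nmid\br{R}$. Label the selected rows by $I_1$, and likewise the selected columns. Then:
\begin{equation}\label{start}
\parbox{0.82\textwidth}{no two rows of $I_1$ have a common neighbour, no two columns of $I_1$ have a common neighbour, and no edge lies in $I_1\times I_1$.}
\end{equation}

To label the other vertices we use the following observation. Given $O(n)$ subsets of size $O(d)$ of a set of size $q-1-s$, there is an ordering of the set in which any $4s$ consecutive elements include at most five from each subset. Indeed, in a random ordering a given subset fails at a given place with probability $O((d/n)^6)=O(n^{-12/5})$, and there are only $O(n^2)$ pairs to consider.

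Put $I_j^+:=I_{j-1}\cup I_j\cup I_{j+1}$, with $I_{L+1}:=\emptyset$, so that $|I_j^+|\leq 4s$. First order the unselected columns, taking as subsets the neighbourhood of each row and the union of the neighbourhoods of the selected rows. Then order the unselected rows, taking as subsets the neighbourhoods of the sets of columns $I_j^+$. In both cases we intersect the subsets with the set being ordered.

Now count the cells of the support of $R$ in $I_i^+\times I_j^+$. By \eqref{start}, at most five lie in selected rows. At most five unselected rows contain such a cell, and each of them contains at most five in unselected columns and one in a selected column. So there are at most $35$ in all.

Call two cells of the support \emph{near} if they lie in $I_i\times I_j$ and $I_{i'}\times I_{j'}$ with $|i-i'|\leq 1$ and $|j-j'|\leq 1$. Choose partners for the cells $(a,C)\in I_i\times I_j$ of the support one at a time. If $i=1$, we must take $b=0$. Otherwise choose $b\in I_{i-1}$ different from the rows of all near cells, and from the row partners already attached to them. This excludes at most $69<s$ values. Choose $D$ in the same way.

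Suppose that the squares of $(a,C)$ and $(a',C')$ meet, and let $b',D'$ be the partners of the latter. Then the two cells are near. By the choice of partners, either $a=a'$ or $b=b'=0$, and either $C=C'$ or $D=D'=0$. A partner is $0$ only when the corresponding vertex lies in $I_1$. So \eqref{start} gives $(a,C)=(a',C')$ in every case.
\end{proof}

\section{Proof of Theorem \ref{main}}

We need two computations on $\SU(k)$ for $k\in\{2,3\}$. The first gives a polynomial with $p$-integral coefficients that acts as a delta function. Let $E_{vv}$ be the diagonal matrix units. We say that a function of a unitary matrix $S$ has \emph{degree at most $\delta$} if it is a polynomial of degree at most $\delta$ in the entries of the projections $SE_{vv}S^{-1}$.

\begin{lem}\label{kernel}
Let $k\leq 3$, and let $p>4\delta+2$ be prime. There is a polynomial $K$ in $k-1$ variables, of degree at most $3\delta$ and with coefficients in $\Z_{(p)}$, such that
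$$\int_{\SU(k)}K\big(|S_{11}|^2,\ldots,|S_{k-1,k-1}|^2\big)F(S)\,dS=F(1)$$
for every $F$ of degree at most $\delta$.
\end{lem}

\begin{proof}
The integrand is invariant under scalars, so we may integrate over $\U(k)$. We use induction on $k$, starting from $K=1$ when $k=1$. Let $K'$ be the polynomial for $k-1$, and put $G(S):=K'(|S_{22}|^2,\ldots,|S_{k-1,k-1}|^2)F(S)$. This has degree at most $\delta':=\delta+\deg K'$.

Average $G$ on both sides over $\U(1)\times\U(k-1)$. The result depends only on $t:=|S_{11}|^2$; call it $g(t)$. Evaluating at the rotation through an angle $\phi$ in the first two coordinates shows that $g(\cos^2\phi)$ is a trigonometric polynomial of degree at most $2\delta'$. So $g$ is a polynomial of degree at most $\delta'$. By the induction hypothesis, $g(1)=F(1)$.

The density of $t$ is $(k-1)(1-t)^{k-2}$. It therefore suffices to take $K:=K_1(|S_{11}|^2)K'$, where $K_1$ has degree at most $\delta'$ and satisfies
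$$\int_0^1K_1(t)g(t)(k-1)(1-t)^{k-2}\,dt=g(1)$$
for all polynomials $g$ of degree at most $\delta'$. In the basis $(1-t)^i$, this is a linear system with integral right-hand side and matrix
$$\Big(\frac{k-1}{i+j+k-1}\Big)_{0\leq i,j\leq\delta'}.$$
We have $\delta'=\delta$ for $k=2$ and $\delta'\leq 2\delta$ for $k=3$. So the entries lie in $\Z_{(p)}$. By Cauchy's formula, the determinant is a ratio of products of positive integers less than $p$. Hence $K_1$ exists and has coefficients in $\Z_{(p)}$, and $\deg K\leq\delta'+\deg K'\leq 3\delta$.
\end{proof}

For the second computation, put $N:=\diag(1,0)$ if $k=2$ and $N:=\diag(1,0,-1)$ if $k=3$, and let
$$\mu(e):=\int_{\SU(k)}\big(\det\,[N,SNS^{-1}]\big)^e\,dS.$$

\begin{lem}\label{moment}
If $k=2$, then $\mu(e)=e!^2/(2e+1)!$. If $k=3$ and $e$ is even, then
$$\mu(e)=\pm\frac{2\cdot 4^e\,(e/2)!^3}{(e+1)\,(3e/2+2)!}.$$
\end{lem}

\begin{proof}
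For $k=2$ the determinant is $t(1-t)$, where $t=|S_{11}|^2$ is uniform on $[0,1]$.

For $k=3$ it is a multiple of Jarlskog's invariant \cite{jarlskog}. Let $z$ and $y$ be the first and third columns of $S$, so that $P:=SNS^{-1}$ has entries $P_{ij}=z_i\bar{z}_j-y_i\bar{y}_j$. Then $\det\,[N,P]=-4i\im(P_{12}P_{23}P_{31})$. The numbers $w_i:=z_i\bar{y}_i$ sum to zero, so
$$\mathcal{J}:=\im(w_1\bar{w}_2)=\im(w_2\bar{w}_3)=\im(w_3\bar{w}_1).$$
Expanding the product gives
$$\im(P_{12}P_{23}P_{31})=\sum_i(|z_i|^2+|y_i|^2)\mathcal{J}=2\mathcal{J}.$$

Condition on $z$, and multiply the coordinates by phases so that all $z_i\geq 0$. Write $y=\lambda o+\lambda'o'$, where $(o,o',z)$ is a positively oriented real orthonormal basis. Then $(\lambda,\lambda')$ is uniform on the unit sphere of $\C^2$, and $\mathcal{J}=z_1z_2z_3\im(\bar{\lambda}\lambda')$. Here $\im(\bar{\lambda}\lambda')$ is uniform on $[-\frac12,\frac12]$, and $(z_1^2,z_2^2,z_3^2)$ is uniform on the simplex. Hence
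$$\E\mathcal{J}^e=\frac{2^{-e}}{e+1}\cdot\frac{2\,(e/2)!^3}{(3e/2+2)!},$$
and $\mu(e)=(-8i)^e\,\E\mathcal{J}^e$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
After reordering its rows, the direct sum of a $(k_1,\ell)$-pattern and a $(k_2,\ell)$-pattern of order $n$ is a $(k_1+k_2,\ell)$-pattern. Its coefficient is, up to sign, the product of the two coefficients. So we may assume that $k\in\{2,3\}$.

By the theorem of Baker, Harman and Pintz \cite{bhp}, the interval $[x-x^{0.525},x]$ contains a prime for all large $x$. Take such a prime $p$ with $x=n-\ell$. Then $1\leq h\leq n^{3/5}$ for large $n$. Apply Proposition \ref{graph} with $d:=kh$ to obtain $R$, its partners and its squares. The squares contain only $O(d)$ cells in any one row or column. In particular we can choose $C_1,\ldots,C_h$ so that no square contains a reserved cell.

\emph{Step 1: the differences.} Put $N_C:=S_CNS_C^{-1}$ and
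$$\tau_a(C,D):=\tr\big(Y_{aC}NY_{aC}^{-1}\,Y_{aD}NY_{aD}^{-1}\big)=\sum_{v,w}N_{vv}N_{ww}\,t_a(C,v;D,w).$$
Write $\cdots$ for terms of degree at least two in the entries of the $\Phi_a$. We have $Y_{aC}NY_{aC}^{-1}=N_C+[\Phi_a\chi_C,N_C]+\cdots$, and therefore
\begin{equation}\label{firstorder}
\tau_a(C,D)-\tau_b(C,D)=\tr\big((\Phi_a-\Phi_b)(\chi_C-\chi_D)[N_C,N_D]\big)+\cdots.
\end{equation}
In the products below, $(a,C)$ runs over the support of $R$, and $b,D$ are its partners. Define
$$f_1:=\prod_{(a,C)}\big(\tau_a(C,D)-\tau_b(C,D)\big)^{R_{aC}}.$$
The squares are disjoint and $R_{aC}\leq\ell$, so $f_1$ is admissible. It has $d(q-1)$ factors, each vanishing at $\Phi=0$, and there are exactly $d(q-1)$ variables in the matrices $\Phi_a$. So in $\int QBf_1f_2$, for any admissible $f_2$, we may keep only the first-order term of each factor \eqref{firstorder}, and we may put $\Phi=0$ in $B$ and in $f_2$. Since $B=1$ at $\Phi=0$, we obtain
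\begin{equation}\label{topdegree}
\int QBf_1f_2=f_2|_{\Phi=0}\cdot F(S),
\end{equation}
where
$$F(S):=\int Q\prod_{(a,C)}\Big(\tr\big((\Phi_a-\Phi_b)(\chi_C-\chi_D)[N_C,N_D]\big)\Big)^{R_{aC}}.$$
An index $C$ occurs in at most $d$ factors as the column of a cell, and in at most $2sd$ factors as a partner. So $F$ has degree at most $\delta:=3sd$ in each $S_C$.

\emph{Step 2: making the $S_C$ equal on each interval.} Let $j^*$ be the least element of $I_j$. For each other $C\in I_j$, set aside $3\delta$ indices $a\neq 0$ such that no square meets $\{a\}\times I_j$. Use disjoint sets of indices for the different $C\in I_j$. This is possible because $O(d)$ indices are needed or excluded, and $d=o(q)$.

Take $K$ from Lemma \ref{kernel}, noting that $p>4\delta+2$. In each monomial of $K$, replace each occurrence of the $v$th variable by $t_a(C,v;j^*,v)$, using a different one of the indices $a$ set aside for $C$ each time. Let $f_2$ be the product of the resulting expressions over all $j$ and all $C\in I_j\setminus\{j^*\}$. Then $f_1f_2$ is admissible.

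At $\Phi=0$ we have $t_a(C,v;j^*,v)=|(S_{j^*}^{-1}S_C)_{vv}|^2$. So by \eqref{topdegree} and Lemma \ref{kernel}, integrating over $S_C$ has the effect of putting $S_C=S_{j^*}$ in $F$. Doing this for each $C$ in turn shows that $\mathcal{I}(f_1f_2)$ is the integral of $F$ over the $S_{j^*}$, with $S_C=S_{j^*}$ for all $C\in I_j$.

\emph{Step 3: evaluating $F$.} For such $S$, the commutator $[N_C,N_D]$ in every factor of $F$ with $C\in I_j$ equals
$$M_j:=[N_{j^*},N_{(j-1)^*}].$$
Change variables from the $\chi_C$ to $\chi_0$ and $\omega_C:=\chi_C-\chi_0$. The $d(q-1)$ traces involve only the $\omega_C$, and they use up all of their entries. So in $Q$ we may replace each $\chi_{C_i}$ by $\chi_0$, after which $Q$ integrates over $\chi_0$ to $\pm 1$.

Now expand each $\Phi_a-\Phi_b$. In a surviving term, each $\Phi_a$ with $a\neq 0$ occurs exactly $d$ times. So the sum of the chosen subscripts is the one obtained by always choosing $\Phi_a$. Since $b<a$, that is the only possible choice. For the same reason we must always choose $\omega_C$ from $\omega_C-\omega_D$.

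For $C\in I_j$, the remaining integrand depends on $\omega_C$ only through $\omega_CM_j$. Removing $M_j$ produces a factor $\det(M_j)^h$, since $\omega_C$ has $h$ rows. Finally, $\tr(\Phi_a\omega_C)$ is the dot product of two vectors of $d$ anticommuting variables. So \eqref{grassmann} gives
$$F(S)=\pm\br{R}\prod_{j=1}^L\det(M_j)^{h|I_j|}.$$
The matrices $S_{j^*}^{-1}S_{(j-1)^*}$ are independent and Haar distributed. Hence
$$\mathcal{I}(f_1f_2)=\pm\br{R}\prod_{j=1}^L\mu(h|I_j|).$$

If $k=3$, every exponent $h|I_j|$ is even. This is clear for $j<L$, since $s$ is even. If $|I_L|$ is odd, then $q$ is even, so $n$ is even, and so is $h=n+3-p$. The exponents are $O(n^{3/5})$, so in both cases Lemma \ref{moment} shows that each $\mu(h|I_j|)$ is a unit of $\Z_{(p)}$. So is $\br{R}$. Therefore $\mathcal{I}(f_1f_2)$ is a unit, and Proposition \ref{criterion} applies.
\end{proof}

\section{Acknowledgements}

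This paper grew out of Alpoge's note \cite{alpoge}, whose integral formula is used in \eqref{haar}. The question answered by Corollary \ref{rota}(a), the strategy of reducing modulo a nearby prime, and Lemma \ref{prune} come from the work of Yeliussizov \cite{yeliussizov} and Ercan \cite{ercanlinear, ercanprime}.

\end{document}
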